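\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\title[The strong Novikov conjecture and birational groups]{The strong Novikov conjecture and groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an irreducible variety of any dimension over a field of characteristic zero. We prove the strong Novikov conjecture with coefficients for every countable group of birational transformations of $X$. The main step is to show that every countable group of automorphisms of $X$ is exact. It follows that the automorphism group of a finitely generated linear group in characteristic zero is exact.
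\end{abstract}

\maketitle

\section{Introduction}

The Novikov conjecture predicts that the higher signatures of a closed oriented manifold depend only on its oriented homotopy type. The operator algebraic approach to it goes through the Baum--Connes assembly map
$$\mu:KK^\Gamma_*(\mathcal E\Gamma,B)\to K_*(B\rtimes_{\mathrm r}\Gamma),$$
where $\Gamma$ is a countable group, $\mathcal E\Gamma$ is its universal proper space, and $B$ is a $\Gamma$-$C^*$-algebra. One says that $\Gamma$ satisfies the strong Novikov conjecture with coefficients if $\mu$ is injective for every $B$. This holds when $\Gamma$ is exact, that is, when it acts amenably on a compact space \cite{Hig}, and more generally when it embeds coarsely into Hilbert space \cite{Yu,STY}. A group for which injectivity fails, even with $B=\C$, is constructed in the recent preprint \cite{OAI}.

Guentner, Higson and Weinberger \cite{GHW} proved that countable linear groups are exact. It is natural to ask what happens when linear maps are replaced by polynomial or rational maps. The resulting groups need not be linear. For example, $\Aut(F_3)$ acts faithfully on the affine variety $SL_2(\C)^3$, and it is not linear \cite{FP}. Exactness is known for mapping class groups \cite{Ham,Kida}, and for the automorphism and outer automorphism groups of free groups, torsion-free hyperbolic groups and right-angled Artin groups \cite{BGH}. Those proofs use the geometry of laminations and trees. There are also results for groups of diffeomorphisms of closed manifolds, under discreteness hypotheses \cite{GWY,DT}. To our knowledge, the strong Novikov conjecture was open for countable subgroups of $\Aut(\mathbb A^n_\C)$ and of the Cremona group $\Bir(\mathbb P^n_\C)$ for every $n\geq3$.

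In \cite{Deng}, Deng proved the strong Novikov conjecture with coefficients for extensions of coarsely embeddable groups, although such an extension need not be coarsely embeddable \cite{AT}. His idea is to twist the assembly map by an algebra $C(Y)\otimes\mathcal A(\mathcal H)$. The second factor comes from an affine action on Hilbert spaces which is not proper. The compact convex space $Y$ is assembled from the subgroups responsible for the failure of properness. We apply this idea to a birational group acting on the Hilbert space spanned by the divisorial valuations. The subgroups which arise are groups of automorphisms in codimension one, and most of the paper is devoted to proving that they are exact.

We obtain two theorems.

\begin{thm}\label{main}
Let $X$ be an irreducible variety over a field of characteristic zero, and let $\Gamma$ be a countable subgroup of $\Bir(X)$. Then
$$\mu:KK^\Gamma_*(\mathcal E\Gamma,B)\to K_*(B\rtimes_{\mathrm r}\Gamma)$$
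is injective for every $\Gamma$-$C^*$-algebra $B$.
\end{thm}

\begin{thm}\label{aut}
Let $X$ be a reduced separated scheme of finite type over a field of characteristic zero. Then every countable subgroup of $\Aut(X)$ is exact.
\end{thm}

In particular, the countable subgroups of $\Bir(\mathbb P^n_\C)$ satisfy the Novikov conjecture for all $n$. The countable subgroups of $\Aut(\mathbb A^n_\C)$ also satisfy the coarse Baum--Connes conjecture, by \cite{Yu}. If $H\leq GL_N(\C)$ is finitely generated, then $\Aut(H)$ acts faithfully on the variety $\Hom(H,GL_N(\C))$. This gives the following consequence.

\begin{cor}
The automorphism group of a finitely generated linear group over a field of characteristic zero is exact.
\end{cor}

We do not treat positive characteristic, and we do not decide whether all the groups in Theorem \ref{main} are exact.

The action on divisors that we use is due to Cantat--Cornulier \cite{CC} and Lonjou--Urech \cite{LU}. Our proof of exactness follows the inductive scheme of \cite{Oz,Kida,BGH}, in which points at infinity are sent almost equivariantly to a countable set with simpler stabilizers. Here the points at infinity are valuations. The main new tool is Proposition \ref{enlarge}, which deforms a valuation canonically towards the Abhyankar valuations. It is a substitute, in any dimension, for moving along a segment of the valuative tree of Favre and Jonsson \cite{FJ}.

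The paper is arranged as follows. In Section 2, we construct the space $Y$ for an action with exact stabilizers. In Section 3, we replace divisorial valuations by absolute values for which all derivations are uniformly bounded. In Section 4, we deform such absolute values. In Section 5, we prove exactness for groups preserving a linear system. In Section 6, we deduce Theorem \ref{aut} and use the Bott map to prove Theorem \ref{main}.

\section{Exact groups and compact spaces associated with stabilizers}

In this section, we recall some facts on exact groups and adapt the space $Y$ of \cite{Deng} to a family of stabilizers. Probability measures on a discrete set are compared in the $\ell^1$-norm. A family of measures has \emph{finite total support} if one finite set supports all of them.

\subsection{Exact groups}
An action of a countable group $G$ on a compact space $Y$ is \emph{amenable} if there are continuous maps $\pi_j:Y\to\Prob(G)$, each with finite total support, such that $\sup_y\|\pi_j(sy)-s\pi_j(y)\|\to0$ for all $s\in G$. The group is \emph{exact} if it has such an action on a nonempty compact space, which may be taken metrizable. We use the following facts; see \cite[Chapter 5]{BO} and \cite{GHW}.
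\begin{enumerate}
\item Amenable groups and linear groups are exact. Exactness passes to subgroups, extensions and increasing unions.
\item $G$ is exact if and only if, for all finite $F\subset G$ and $\varepsilon>0$, there is $\zeta:G\to\Prob(G)$ with finite total support such that $\|\zeta(sg)-s\zeta(g)\|<\varepsilon$ for $s\in F$, $g\in G$.
\item The action of $GL_r(\Z)$ on the variety of complete flags in $\C^r$ is amenable.
\end{enumerate}
Exactness also passes to the quotient by an amenable normal subgroup $N$. Indeed, $G/N$ acts on the nonempty compact space of $N$-invariant probability measures on $Y$. Integrating $\pi_j$ and pushing forward to $G/N$ shows that this action is amenable.

\subsection{The space $Y$}

\begin{lem}\label{Y}
Let $G$ act on a countable set $\mathcal P$ with exact stabilizers. There are a nonempty compact metrizable convex set $Y$ with an affine $G$-action, and continuous maps $\eta_j(p,\cdot):Y\to\Prob(G)$ for $p\in\mathcal P$, each with finite total support, such that
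$$\lim_{j\to\infty}\sup_{y\in Y}\|\eta_j(sp,sy)-s\eta_j(p,y)\|=0\qquad(s\in G,\ p\in\mathcal P).$$
\end{lem}

\begin{proof}
Consider an orbit $G/H$, and choose an amenable compact metrizable $H$-space $Y'_H$ with maps $\pi_j$. Let $Y_H$ be the compact space of maps $y:G\to Y'_H$ with $y(hg)=hy(g)$ for $h\in H$. The group $G$ acts by $(sy)(g)=y(gs)$. Fix coset representatives $k$, and put $\eta_j(kH,y)=k\pi_j(y(k^{-1}))$. If $sk=k'h$, then
$$\eta_j(skH,sy)=k'\pi_j(hy(k^{-1})),\qquad s\eta_j(kH,y)=k'h\pi_j(y(k^{-1})).$$
The difference tends to zero uniformly in $y$. Let $Y$ be the space of probability measures on the product of the $Y_H$ over all orbits, and extend $\eta_j$ by integration.
\end{proof}

The following consequence is a form of a criterion of Ozawa \cite{Oz}.

\begin{lem}\label{criterion}
Let $G$ and $\mathcal P$ be as above. Suppose that for all finite $F\subset G$ and $\varepsilon>0$ there is $\nu:G\to\Prob(\mathcal P)$ with finite total support such that $\|\nu(sg)-s\nu(g)\|<\varepsilon$ for $s\in F$, $g\in G$. Then $G$ is exact.
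\end{lem}

\begin{proof}
Fix $y\in Y$ and put $\zeta(g)=\sum_p\nu(g)(p)\,\eta_j(p,gy)$. This map has finite total support. For large $j$, it satisfies $\|\zeta(sg)-s\zeta(g)\|<2\varepsilon$ for $s\in F$ and $g\in G$.
\end{proof}

\section{Absolute values on finitely generated fields}

In Sections 3 and 4, $K$ is a finitely generated extension of $\Q$ of transcendence degree $n\geq1$, and $\Der$ is the $K$-vector space of its derivations. An \emph{absolute value} is non-archimedean and trivial on $\Q$. The trivial absolute value is allowed. We write $\Lambda(v)=\log|K^*|_v\subset\R$ for the value group and $\kappa(v)$ for the residue field. The group $\Aut(K)$ acts by $|f|_{gv}=|g^{-1}f|_v$, and on $\Der$ by conjugation. Let $\mathcal D$ be the countable set of prime divisors on smooth $\Q$-varieties with function field $K$, each identified with its valuation $\ord_E:K^*\to\Z$.

\subsection{Bounded sets of absolute values}
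For $\partial\in\Der$, put
$$\|\partial\|_v=\sup_{f\in K^*}|\partial f/f|_v.$$
The supremum may be computed on any subring with fraction field $K$. We call $v$ \emph{thick} if $\|\partial\|_v<\infty$ for all $\partial$. This norm is dual to the K\"ahler seminorm studied in \cite{Tem}.

Fix a transcendence basis $z=(z_1,\dots,z_n)$ and put $D_i=\partial/\partial z_i$. Fix a finite set $A_0$ containing $1$ and the $z_i$ such that $S=\Q[A_0]$ has fraction field $K$ and is stable under the $D_i$. Every finitely generated subring lies in such a ring, since a ring of this kind is obtained by enlarging it and inverting one element. We say that $w$ \emph{dominates} $v$ if $|f|_w\geq|f|_v$ for all $f\in S$.

\begin{defn}
A set $\mathcal B$ of absolute values is \emph{bounded} if there are $C>1$ and a finite set $A\subset K$ such that every $w\in\mathcal B$ satisfies:
\begin{enumerate}
\item $|a|_w\leq C$ for $a\in A_0$, and $\|D_i\|_w\leq C$ for all $i$;
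\item either $w$ is trivial, or $\max_{a\in A}|a|_w\geq1+1/C$.
\end{enumerate}
\end{defn}

\begin{lem}\label{bounded}
Let $\mathcal B$ be bounded.
\begin{enumerate}
\item For $f\in K^*$, the numbers $\log|f|_w$ with $w\in\mathcal B$ are bounded. Hence $g\mathcal B$ is bounded for $g\in\Aut(K)$. Every limit of elements of $\mathcal B$ along an ultrafilter is a thick absolute value, and it is trivial only if almost all the terms are trivial.
\item There is $\varepsilon_{\mathcal B}>0$ with the following property. If $w\in\mathcal B$, $g\in\Aut(K)$ and $|ga-a|_w<\varepsilon_{\mathcal B}$ for all $a\in A_0$, then $gw=w$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each element of $S$ is bounded above on $\mathcal B$. A nonzero $f\in S$ divides in $S$ a nonzero polynomial $P\in\Q[z]$. Some derivative of $P$ of order $\deg P$ is a nonzero rational number, so $|P|_w\geq C^{-\deg P}$. This bounds $|f|_w$ below. The other assertions follow.

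(2) Suppose that $|ga-a|_w<\varepsilon<1/C$ for $a\in A_0$. The series
$$g'f=\sum_I\frac{D^If}{I!}(gz-z)^I$$
defines a ring homomorphism from $K$ to its completion, with $|g'f-f|_w\leq C\varepsilon|f|_w$. Thus $g'$ is isometric, and it agrees with $g$ on $\Q(z)$. Let $P$ be the minimal polynomial of $a\in A_0$ over $\Q(z)$. Then $ga$ and $g'a$ are roots of $g'P$ at distance at most $C^2\varepsilon$. The Taylor coefficients of $g'P$ at $g'a$ have absolute values $|P^{(k)}(a)|_w$. By (1), these are bounded above, and the linear one is bounded below, uniformly on $\mathcal B$. For small $\varepsilon$ we conclude that $ga=g'a$. Hence $g=g'$.
\end{proof}

\subsection{Thickening divisorial valuations}
We now replace a divisorial valuation by the Gauss norm of a random polydisc. The shape of the polydisc is governed by a flag.

\begin{prop}\label{thicken}
Let $F\subset\Aut(K)$ be finite and $\varepsilon>0$. There is a bounded set $\mathcal B$ and, for each $E\in\mathcal D$ and each complete flag $\mathcal F$ in $\Der$, a finitely supported probability measure $\theta(E,\mathcal F)$ on $\mathcal B$, such that:
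\begin{enumerate}
\item each $w$ in its support dominates $e^{-\lambda\ord_E}$ for some $\lambda>0$;
\item $\|\theta(sE,s\mathcal F)-s\theta(E,\mathcal F)\|<\varepsilon$ for $s\in F$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume that $1\in F=F^{-1}$. Choose finite sets $A_k$, $k\geq1$, such that $FA_{k-1}\subset A_k$ and $\Q[A_k]$ is stable under the $D_i$. We will choose large integers $L$, $M$, $\Delta$, in this order.

\emph{The scale.} Put $\ell_k=\max_{a\in A_k}(-\ord_Ea)\geq0$. Choose $k$ uniformly in $\{1,\dots,L\}$. If $\ell_k=0$, let $w$ be trivial; then (1) holds. Otherwise choose $\lambda$ uniformly among the $M$ elements of $2^\Z$ with $2^{-M}<\lambda\ell_k\leq1$, and write $|\cdot|=e^{-\lambda\ord_E}$. Note that $\lambda\leq1$ and $|a|\leq e$ on $A_k$. For $a\in A_k$, the derivative $D^Ia$ is a polynomial in $A_k$ of degree $O(|I|+1)$. So there is $C_0>1$, depending only on $A_1,\dots,A_L$, with
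\begin{equation}\label{taylor}
|D^Ia|\leq C_0^{|I|+1}\qquad(a\in A_k).
\end{equation}

\emph{The polydisc.} Identify $T\in K^n$ with $\sum T_iD_i$, and give $\Der$ the norm $N(T)=\max|T_i|$. Choose an $N$-orthonormal basis $e_1,\dots,e_n$ adapted to $\mathcal F$. Choose $t$ uniformly in
$$(\lambda\Z)^n\cap\prod_{i=1}^n[(2n+2i)\Delta,(2n+2i+1)\Delta],$$
and let $\mathbb D_t=\{\sum x_ie_i:|x_i|\leq e^{-t_i}\}$. We take points of this polydisc in arbitrary complete extensions of $K$. For large $\Delta$ and $f\in\Q[A_k]$, the Taylor series $\tau f=\sum_I(D^If/I!)T^I$ converges on $\mathbb D_t$ by \eqref{taylor}. Let $|f|_w$ be its supremum norm there. This is a Gauss norm, so $w$ extends to an absolute value on $K$. It is determined on $S$, and depends only on $(\lambda,t)$. Let $\theta(E,\mathcal F)$ be the law of $w$.

Evaluating at $T=0$ gives $|f|_w\geq|f|$ on $\Q[A_k]$. This proves (1), and shows that $\max_{A_L}|a|_w\geq\exp(2^{-M})$. Also $|a|_w\leq C_0$ on $A_0$. Finally, $\tau D_i=(\partial/\partial T_i)\tau$ gives $\|D_i\|_w\leq e^{t_n}$. Hence all the resulting $w$ lie in one bounded set.

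\emph{Comparison of scales.} The measure $s^{-1}\theta(sE,s\mathcal F)$ is obtained by the same construction for $(E,\mathcal F)$, starting from $z'=s^{-1}z$ and $A'_k=s^{-1}A_k$. We mark its ingredients with primes. We have $\ell_{k-1}\leq\ell'_k\leq\ell_{k+1}$.

Any $n+1$ elements $a_0,\dots,a_n$ of $K^*$ satisfy a polynomial relation over $\Q$, in which two distinct monomials must have the same order. So $\sum n_j\ord_Ea_j=0$ for integers $n_j$, not all zero, which are bounded independently of $E$. Apply this to elements of $A_{L+1}$ realizing the $\ell_{k+1}$. We obtain $C_1>1$, independent of $E$, such that $\ell_{k+1}>C_1\ell_k$ for at most $n$ indices $0\leq k\leq L$. Thus $\ell_{k+1}\leq C_1^2\ell_{k-1}$ for all but $2n$ values of $k\in\{1,\dots,L\}$. Counting the trivial outcome as one more value of $\lambda$, the laws of $\lambda$ and $\lambda'$ differ by at most $4n/L+O((1+\log C_1)/M)$.

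\emph{Comparison of polydiscs.} Fix a value of $\lambda$ occurring in both constructions. Since $z'\subset A_1$ and $z\subset A'_1$, estimate \eqref{taylor} applies to both changes of coordinates. In particular $C_0^{-2}N\leq N'\leq C_0^2N$. Write $e'_j=\sum_{i\leq j}b_{ij}e_i$. Then $|b_{ij}|\leq C_0^2$ and $|b_{jj}|\geq C_0^{-2}$. Put $t'_j=t_j+\log|b_{jj}|$. Since $t_j-t_i\geq\Delta$ for $i<j$, the Jacobian matrix $J$ of $z'$ with respect to $z$ maps $\mathbb D_t$ onto $\mathbb D'_{t'}$ when $\Delta$ is large.

We have $\tau f=(\tau'f)\circ h$, where $h(T)=\tau z'-z'=JT+h_2(T)$. On $\mathbb D_t$, the coordinates of $h_2$ are bounded by $C_0^3e^{-2t_1}$. This is at most $e^{-t'_n}$ for large $\Delta$, since $2t_1-t_n\geq3\Delta$. Thus $h(\mathbb D_t)\subset\mathbb D'_{t'}$, and $|f|_w\leq|f|_{w'}$ on $S$. The same argument gives the reverse inequality, so $w=w'$. The translation $t\mapsto t'$ preserves $(\lambda\Z)^n$ and has size at most $2\log C_0$. Hence the conditional laws of $w$ and $w'$ differ by $O(\log C_0/\Delta)$. This proves (2).
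\end{proof}

\section{Deformations of thick absolute values}

For an absolute value $v$, let $\gr K=\bigoplus_{r>0}K_{\leq r}/K_{<r}$ be the associated graded ring. It is a domain whose nonzero homogeneous elements are invertible. Let $d(v)$ be the transcendence degree of its fraction field over $\Q$. This is the rational rank of $\Lambda(v)$ plus the transcendence degree of $\kappa(v)$. We have $d(v)\leq n$, and $v$ is called \emph{Abhyankar} if $d(v)=n$.

The main result of this section is the following.

\begin{prop}\label{enlarge}
Let $v$ be thick with $d(v)<n$. There are absolute values $v_\rho$, defined for $\rho>1$ near $1$, and a finite set $\mathcal C(v)\subset\R/\Lambda(v)$, such that:
\begin{enumerate}
\item $v_\rho$ is thick and nontrivial, it dominates $v$, and $d(v_\rho)>d(v)$;
\item $\Lambda(v_\rho)$ lies in the group generated by $\Lambda(v)$ and the cosets $\log\rho-c$, $c\in\mathcal C(v)$;
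\item for $g\in\Aut(K)$ we have $\mathcal C(gv)=\mathcal C(v)$, and $(gv)_\rho=g(v_\rho)$ for $\rho$ sufficiently near $1$.
\end{enumerate}
\end{prop}

We fix such a $v$ and omit it from the notation until the proposition is proved.

\subsection{Overconvergent flows}
A nonzero derivation $\partial$ is \emph{strict} if $|\partial f|<\|\partial\||f|$ for all $f\neq0$. It is a \emph{coordinate derivation} if $\partial=\partial/\partial x_n$ for some transcendence basis $x$.

Strict coordinate derivations exist. Choose $x_1,\dots,x_d$, with $d=d(v)$, whose initial forms are a transcendence basis of $\gr K$. Complete them to a transcendence basis of $K$. Then $\partial/\partial x_n$ induces a derivation of $\gr K$ of degree $\|\partial/\partial x_n\|$ which kills a transcendence basis. In characteristic zero this induced derivation vanishes, which means that $\partial/\partial x_n$ is strict.

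Let $\partial_1,\dots,\partial_j$ be strict coordinate derivations, with repetitions allowed, and put $r_i=\|\partial_i\|^{-1}$. For a series $f=\sum f_IT^I$ in $T_1,\dots,T_j$, put
$$|f|_\rho=\sup_I|f_I|r^I\rho^{|I|}.$$
For coefficients in $\Der$ we use the same formula with operator norms. The series is \emph{overconvergent} if $|f|_\rho<\infty$ for some $\rho>1$. In this case $|f|_\rho\to|f|_1$ as $\rho\downarrow1$. Let $\Pi$ be the group of automorphisms of $K[[T]]$ generated by the $\phi_i=\exp(T_i\partial_i)$.

\begin{lem}\label{over}
For $\phi\in\Pi$, $f\in K$ and $\epsilon\in\Der$, the series $\phi f$ and $\phi\epsilon\phi^{-1}$ are overconvergent.
\end{lem}

\begin{proof}
The operator $\phi-1$ is a series of nonempty words in the $T_i\partial_i$ with rational coefficients. Therefore
\begin{equation}\label{small}
|\phi f-f|_1\leq\max_ir_i|\partial_if|<|f|\qquad(f\neq0).
\end{equation}
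We argue by induction on the word length of $\phi$. Write $\phi=\psi\phi_i^{\pm1}$, and choose $x$ with $\partial_i=\partial/\partial x_n$. Then $\phi x_k=\psi x_k$ for $k<n$, and $\phi x_n=\psi x_n\pm T_i$. So $\phi p$ is overconvergent for $p\in\Q[x]$. If $p\neq0$, then \eqref{small} shows that $\phi p$ is a unit on the closed polydisc of radii $\rho r_i$ for some $\rho>1$.

For $f\in K$, choose $p$ such that the minimal polynomial $P$ of $f$ over $\Q(x)$ has coefficients in $\Q[x,1/p]$ and has invertible discriminant there. Then $\phi f$ is a formal root of $\phi P$, and $\phi P$ defines a finite \'etale cover of a closed polydisc of radii $\rho r_i$ with $\rho>1$. Substitute $T_i=t_iT$, where the $t_i$ are indeterminates with Gauss norms $r_i$. This preserves the norms $|\cdot|_\rho$ and reduces us to a disc. Over a complete algebraically closed field of residue characteristic zero, every finite \'etale cover of a closed disc is trivial \cite[\S6.3]{Ber}. So after extending scalars, $\phi P$ splits into linear factors with convergent coefficients. Hence $|\phi f|_\rho<\infty$.

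Finally, the $\partial/\partial x_k$ commute with $\phi_i$, so
$$\phi\epsilon\phi^{-1}=\sum_k\phi(\epsilon x_k)\;\psi\frac{\partial}{\partial x_k}\psi^{-1}.$$
This is overconvergent by the first part and the induction hypothesis.
\end{proof}

\subsection{A nilpotent Lie algebra}
The operator norm defines a graded module $\gr\Der$ over $\gr K$. It is free of rank at most $n$, since lifts of independent homogeneous elements are independent over $K$. We call the initial form of a derivation its \emph{symbol}. The commutator induces a graded bracket on $\gr\Der$. The symbols of strict derivations span the submodule which acts trivially on $\gr K$, and on this submodule the bracket is $\gr K$-bilinear. Let $\mathfrak n\neq0$ be the Lie algebra over $\gr K$ generated by the symbols of all strict coordinate derivations.

\begin{lem}\label{nil}
The Lie algebra $\mathfrak n$ is nilpotent.
\end{lem}

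\begin{proof}
Suppose that a nonzero graded subalgebra of $\mathfrak n$ equals its derived algebra. Lift a homogeneous basis of it to strict derivations $\delta_k$. For some $c<1$ we can write
$$\delta_k=\sum_{i,j}a_{ijk}[\delta_i,\delta_j]+\epsilon_k,\qquad|a_{ijk}|\|\delta_i\|\|\delta_j\|\leq\|\delta_k\|,\qquad\|\epsilon_k\|\leq c\|\delta_k\|.$$
Put $M(f)=\max_k|\delta_kf|/\|\delta_k\|$. If $M(f)>0$, strictness gives $|[\delta_i,\delta_j]f|<\|\delta_i\|\|\delta_j\|M(f)$. For an index $k$ attaining the maximum, it follows that $|\delta_kf|=|\epsilon_kf|$. Thus $M(f)\leq c|f|$ for all $f$, contrary to the definition of $\|\delta_k\|$. Hence $\mathfrak n$ is solvable.

Lemma \ref{over}, applied to $\phi=\exp(T\partial)$, shows that the symbol of a strict coordinate derivation $\partial$ is $\ad$-nilpotent. By the theorems of Lie and Engel, a finite-dimensional solvable Lie algebra in characteristic zero which is generated by $\ad$-nilpotent elements is nilpotent. We apply this over the fraction field of $\gr K$.
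\end{proof}

Let $j$ be the nilpotency class of $\mathfrak n$, and let $\mathfrak z$ be the last nonzero term of its lower central series. This is a central ideal which depends only on $v$. Choose derivations $\delta_1,\dots,\delta_l$ whose symbols form a basis of $\mathfrak z$, each of the form
\begin{equation}\label{bracket}
\delta=[\partial_1,[\partial_2,\dots,[\partial_{j-1},\partial_j]\dots]],\qquad\|\delta\|=\|\partial_1\|\cdots\|\partial_j\|,
\end{equation}
with strict coordinate derivations $\partial_i$. For a word $\alpha=a_1\cdots a_k$ in the letters $1,\dots,l$, put
$$\delta_\alpha=\delta_{a_1}\cdots\delta_{a_k},\qquad\ad_\alpha=\ad\delta_{a_1}\cdots\ad\delta_{a_k},\qquad s_\alpha=\prod_i\|\delta_{a_i}\|^{-1}.$$

\begin{lem}\label{decay}
For $f\in K$ and $\epsilon\in\Der$, the numbers $s_\alpha|\delta_\alpha f|$ and $s_\alpha\|\ad_\alpha\epsilon\|$ tend to zero exponentially in the length $|\alpha|$.
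\end{lem}

\begin{proof}
Fix $\delta=\delta_a$ as in \eqref{bracket}. Let $\chi\in\Pi$ be the corresponding iterated group commutator of $\phi_1,\dots,\phi_j$, so that
$$\chi=1+T_1\cdots T_j\delta+\text{terms of degree}>j.$$
Put $\xi=(T_1\partial\chi/\partial T_1)\chi^{-1}$. By the product rule, $\xi$ is a finite sum of terms $\pm T_1\psi\partial_1\psi^{-1}$ with $\psi\in\Pi$. It is therefore overconvergent, and so is
$$\zeta=T_1\cdots T_j\,\chi\delta\chi^{-1}-\xi.$$
Moreover, $\zeta$ is a rational Lie series in the $T_i\partial_i$, all of whose terms have degree greater than $j$. Each of the finitely many brackets of degree $j+1$ has $|\cdot|_1<1$, because $\mathfrak n$ has class $j$. Further bracketing does not increase $|\cdot|_1$. Thus $|\zeta|_1<1$, and $|\zeta|_\rho\leq1$ for $\rho$ near $1$.

Put $p_a(h)=|\chi h|_\rho\in[0,\infty]$ for $h\in K$. Then $p_a(h)\geq|h|$. The identity
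$$T_1\cdots T_j\,\chi(\delta h)=T_1\frac{\partial}{\partial T_1}(\chi h)+\zeta(\chi h)$$
gives
\begin{equation}\label{contract}
p_a(\delta_ah)\leq\rho^{-j}\|\delta_a\|\,p_a(h).
\end{equation}
The symbol of any $\delta_b$ is central, so
$$|\chi\delta_b\chi^{-1}-\delta_b|_1\leq\max_ir_i\|[\partial_i,\delta_b]\|<\|\delta_b\|.$$
By Lemma \ref{over}, for $\rho$ near $1$ we therefore have
$$p_a(\delta_bh)\leq\|\delta_b\|p_a(h),\qquad p_a(\epsilon h)\leq Cp_a(h)$$
for all $h$ and some constant $C$. We may also assume that $p_a(f)$ and the $p_a(z_i)$ are finite, and that one $\rho>1$ works for all $a$.

Some letter $a$ occurs at least $|\alpha|/l$ times in $\alpha$. Using this $p_a$ and \eqref{contract}, we get $s_\alpha|\delta_\alpha f|\leq\rho^{-|\alpha|/l}p_a(f)$. The operator $\ad_\alpha\epsilon$ is an integer combination of products of the same letters and one factor $\epsilon$. Thus $s_\alpha|(\ad_\alpha\epsilon)z_i|\leq C\rho^{-|\alpha|/l}p_a(z_i)$. We conclude by the inequality $\|\partial\|\leq\max_i|\partial z_i|\|D_i\|$, valid for every derivation $\partial$.
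\end{proof}

\subsection{The canonical enlargement}

\begin{proof}[Proof of Proposition \ref{enlarge}]
Define
$$|f|_{v_\rho}=\sup_\alpha\rho^{|\alpha|}s_\alpha|\delta_\alpha f|$$
on the set $K_\rho$ of those $f$ for which the terms tend to zero. The empty word is included. By the Leibniz rule, $\Psi(f)=\sum_\alpha(\delta_\alpha f)\alpha$ is a ring homomorphism to the completed shuffle algebra over $K$. The shuffle algebra $\mathrm{Sh}$ over $\Q$ is a polynomial algebra on multihomogeneous generators \cite{Rad}. Our formula is therefore a Gauss norm of $\Psi(f)$. Hence $K_\rho$ is a ring, on which $v_\rho$ is multiplicative and at least $v$. By Lemma \ref{decay}, $S\subset K_\rho$ for $\rho$ near $1$. So $v_\rho$ extends to an absolute value on $K$ which dominates $v$.

We record three properties.
\begin{enumerate}
\item[(a)] For fixed $f\neq0$ and $\rho$ near $1$, the supremum is attained only at the empty word, so $|f|_{v_\rho}=|f|$. This follows from strictness and Lemma \ref{decay}.
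\item[(b)] $\|\delta_a\|_{v_\rho}\leq\rho^{-1}\|\delta_a\|$. This follows from the definition.
\item[(c)] For fixed $\epsilon\in\Der$, we have $\epsilon K_\rho\subset K_\rho$ for $\rho$ near $1$, and $\limsup_{\rho\downarrow1}\|\epsilon\|_{v_\rho}\leq\|\epsilon\|$.
\end{enumerate}
For (c), write $\delta_\alpha\epsilon=\sum(\ad_{\alpha'}\epsilon)\delta_{\alpha''}$, summed over complementary subwords. This gives $\|\epsilon\|_{v_\rho}\leq\sup_\alpha\rho^{|\alpha|}s_\alpha\|\ad_\alpha\epsilon\|$. At $\rho=1$ every term is at most $\|\epsilon\|$, and Lemma \ref{decay} applies.

By (a) and (c), $v_\rho$ is nontrivial and thick for $\rho$ near $1$. Taking initial forms of $\Psi$ embeds the graded ring of $(K_\rho,v_\rho)$ in $\gr K\otimes_\Q\mathrm{Sh}$. By (a), for $\rho$ near $1$ its image contains a transcendence basis of $\gr K$. Since $\|\delta_1\|$ can be computed on $K_\rho$, some $f\in K_\rho$ satisfies $\rho|\delta_1f|>\|\delta_1\||f|$. The initial form of $\Psi(f)$ is then a nonconstant polynomial over $\gr K$. Hence $d(v_\rho)>d(v)$, proving (1).

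Let $\mathcal C(v)$ be the set of classes of the $\log\|\delta_a\|$ modulo $\Lambda(v)$. It records the degrees in which $\mathfrak z$ is nonzero, so it depends only on $v$. Assertion (2) is clear.

For (3), it suffices to show that the germ of $\rho\mapsto v_\rho$ does not depend on the $\delta_a$. Let $\delta'_b$ be another choice, giving $v'_\rho$. Write
$$\delta'_b=\sum_ac_{ba}\delta_a+\epsilon_b,\qquad|c_{ba}|\|\delta_a\|\leq\|\delta'_b\|,\qquad\|\epsilon_b\|<\|\delta'_b\|.$$
For $\rho$ near $1$, properties (a)--(c) show that $\delta'_b$ preserves $K_\rho$ and $\|\delta'_b\|_{v_\rho}\leq\rho^{-1}\|\delta'_b\|$. For $f\in S$ and any word $\beta$, we obtain
$$\rho^{|\beta|}s'_\beta|\delta'_\beta f|\leq\rho^{|\beta|}s'_\beta|\delta'_\beta f|_{v_\rho}\leq|f|_{v_\rho}.$$
Thus $v_\rho$ dominates $v'_\rho$. By symmetry they agree on $S$, hence on $K$.
\end{proof}

\subsection{Abhyankar absolute values}

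\begin{prop}\label{monomial}
Let $w$ be a nontrivial Abhyankar absolute value, and let $q_0$ be the inclusion of $\Lambda=\Lambda(w)$ in $\R$. Then $\Lambda$ is free of finite rank. There are absolute values $w_q$, for $q$ in a convex neighborhood of $q_0$ in $\Hom(\Lambda,\R)$, such that:
\begin{enumerate}
\item $w_{q_0}=w$, and $q\mapsto\log|f|_{w_q}$ is convex for every nonzero $f\in S$;
\item if $q(\Lambda)\subset\Q$, then $w_q=e^{-\lambda\ord_E}$ with $E\in\mathcal D$ and $\lambda\in\Q_{>0}$;
\item for $g\in\Aut(K)$, we have $(gw)_q=g(w_q)$ for $q$ sufficiently near $q_0$.
\end{enumerate}
\end{prop}

\begin{proof}
By monomialization \cite[\S2]{ELS}, $w$ is centered on the local ring $\mathcal O$ of a smooth variety, with regular parameters $y_1,\dots,y_r$ such that the $\log|y_i|_w$ form a basis of $\Lambda$. Distinct monomials have distinct values, so $\kappa(w)$ is the residue field of $\mathcal O$. Let $w_q$ be the monomial absolute value with $\log|y_i|_{w_q}=q(\log|y_i|_w)$. It is the largest absolute value on $\mathcal O$ which is at most $1$ and has these values on the $y_i$. For rational $q$, it comes from the exceptional divisor of a weighted blow-up, which gives (2).

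For nonzero $f\in\mathcal O$, the function $q\mapsto\log|f|_{w_q}$ is a maximum of finitely many linear forms, only one of which is maximal at $q_0$. Consequently, for each $f\in K^*$,
\begin{equation}\label{linear}
\log|f|_{w_q}=q(\log|f|_w)\quad\text{for $q$ near $q_0$}.
\end{equation}
Choose $b\in\mathcal O$ with $S\subset\mathcal O[1/b]$. Then (1) holds on a convex neighborhood where \eqref{linear} holds for $b$.

For (3), we compare with another choice $(\mathcal O',y')$. Write $\mathcal O=R_{\mathfrak p}$ and $\mathcal O'=R'_{\mathfrak p'}$, with $R$ and $R'$ finitely generated. Each generator of $R$ is of the form $a'+h$, with $a'\in\mathcal O'$ and $|h|_w<1$. For $q$ near $q_0$ we still have $|h|_{w'_q}<1$. Thus $w'_q\leq1$ on $R$, and its reduction map on $R$ factors through that of $w$. So $w'_q$ is centered on $\mathcal O$. By \eqref{linear} it agrees with $w_q$ on the $y_i$, and hence $w'_q\leq w_q$ on $\mathcal O$. Choose $b$ with $R'\subset\mathcal O[1/b]$. Applying \eqref{linear} to $b$ extends the inequality to $R'$. By symmetry the opposite inequality holds on $R'$, so $w'_q=w_q$.
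\end{proof}

\section{Exactness of groups preserving a linear system}

Let $K$ be a finitely generated extension of $\Q$. A $\Q$-subspace $V\subset K$ is \emph{admissible} if it contains $1$, generates $K$ as a field, and lies in a finitely generated $\Q$-subalgebra. It may be infinite-dimensional. Let $\gamma=(c,g)\in K^*\rtimes\Aut(K)$ act on $K$ by $\gamma f=c\,g(f)$, and put
$$G_V=\{\gamma:\gamma V=V\}.$$
This countable group acts on absolute values and derivations through $g$. Our goal in this section is the following theorem.

\begin{thm}\label{GV}
If $V$ is admissible, then $G_V$ is exact.
\end{thm}

We use induction on the transcendence degree $n$ of $K$. If $n=0$, then $G_V$ is linear over $\Q$. Assume that $n\geq1$ and that the theorem holds in degree $n-1$. Put $G=G_V$, and choose the ring $S$ of Section 3 to contain $V$.

\subsection{Points at infinity}
A tuple $(w_1,\dots,w_m)$ of absolute values is \emph{complete} if the space
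$$\{f\in V:\max_i|f|_{w_i}\leq C\}$$
is finite-dimensional for every $C$. Completeness is preserved by $G$, by raising the entries to positive powers, and by passing to entries which dominate them. Let $E_1,\dots,E_m$ be the boundary divisors of a normal projective compactification of the normalization of $\operatorname{Spec}S$. The tuple $(e^{-\ord_{E_i}})_i$ is complete, since line bundles on a projective variety have finite-dimensional spaces of sections. We fix this $m$.

A \emph{marked tuple} consists of a complete $m$-tuple of thick absolute values $w_i$, embeddings $\kappa(w_i)\to\C$, and a complete flag $\mathcal F$ in $\Der$. Let $I$ be the discrete $G$-set of marked tuples, and let $I_{\mathcal B}$ consist of those with entries in $\mathcal B$. By Lemma \ref{bounded},
$$Z=\bigcup_{\mathcal B\text{ bounded}}\beta I_{\mathcal B}\subset\beta I$$
is $G$-invariant, and each $\omega\in Z$ has a limit tuple of thick absolute values $v_i(\omega)$.

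A \emph{flagged absolute value} is a thick absolute value $v$ together with a finite nonempty set of complete flags in $\Lambda(v)\otimes_\Z\C$. Since $\Lambda(gv)=\Lambda(v)$, we let $G$ act on $v$ and leave the flags unchanged. Borel measurability refers to the functions $|f|_v$, and to the coordinates of the flags in bases of the form $(\log|a_i|_v)$ with $a_i\in K^*$.

\begin{lem}\label{flag}
Each $v_i$ lifts to an equivariant Borel map from $Z$ to the flagged absolute values.
\end{lem}

\begin{proof}
Let $A\subset K^*$ be finite. For a marked tuple $x$ and $0\leq k\leq n$, consider
$$\{(\partial a/a)_{a\in A}:\partial\in\mathcal F_k\}\subset K^A.$$
Intersect it with the unit ball for $w_i$, reduce to $\kappa(w_i)^A$, and extend scalars to $\C$. This gives a subspace $P_k^A(x)\subset\C^A$ of the same dimension. By compactness of Grassmannians, $P_k^A$ extends continuously to $\beta I$. The spaces increase with $k$, by at most one dimension at each step. If $A\subset A'$, then $P_k^{A'}$ projects into $P_k^A$.

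Put $v=v_i(\omega)$ and
$$Q_k^A=\{\ell\in\Hom(\Lambda(v),\C):(\ell(\log|a|_v))_{a\in A}\in P_k^A(\omega)\}.$$
These finite-dimensional spaces decrease as $A$ grows, so they stabilize to spaces $Q_k$. We have $Q_0=0$ and $\dim Q_k/Q_{k-1}\leq1$.

We claim that $Q_n=\Hom(\Lambda(v),\C)$. Let $\ell\in\Hom(\Lambda(v),\Q)$. Take a smooth projective model on which the divisors of the elements of $A$ have simple normal crossings. At the center of $v$, each $a\in A$ is a unit times a monomial in regular parameters $y_j$. Complete the $y_j$ to \'etale coordinates, and put $\partial=\sum_j\ell(\log|y_j|_v)\,y_j\partial/\partial y_j$. Then
$$|\partial a/a-\ell(\log|a|_v)|_v<1\qquad(a\in A).$$
The same inequalities hold with the norm $w_i$ for $\omega$-almost all $x$. Hence $\ell\in Q_n^A$, which proves the claim.

After deleting repetitions, the annihilators of the $Q_k$ form a complete flag in $\Lambda(v)\otimes\C$. The construction is Borel and equivariant.
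\end{proof}

\subsection{Stabilizers}
Let $\mathcal P$ be the set of finite sets $\Sigma$ of absolute values $e^{-\lambda\ord_E}$, with $E\in\mathcal D$ and $\lambda\in\Q_{>0}$, whose stabilizer $G_\Sigma$ is exact. This is a countable $G$-set.

\begin{prop}\label{stab}
Let $\omega\in Z$, and let $\Sigma$ be a finite set of absolute values of the above form. Suppose that
\begin{equation}\label{dom}
|f|_{v_i(\omega)}\leq\max_{u\in\Sigma}|f|_u\qquad(f\in S)
\end{equation}
whenever $v_i(\omega)$ is nontrivial. Then $\Sigma\in\mathcal P$.
\end{prop}

\begin{proof}
Below, $E$ ranges over the divisors underlying $\Sigma$. Let $G^0$ consist of the $(c,g)\in G$ with $gE=E$ and $\ord_Ec=0$ for all $E$. It is normal in $G_\Sigma$, with virtually abelian quotient. For $N\geq1$, let
$$G^N=\{\gamma\in G^0:\ord_E(\gamma f-f)\geq\ord_Ef+N\text{ for all $f\in K$ and all $E$}\}.$$

\emph{Step 1: $G^N$ is exact for large $N$.} Choose a finite set $V_0\subset V$ which contains $1$ and generates $K$. For $\gamma=(c,g)\in G^N$ and $f\in V_0$, we have $\gamma f-f\in V\subset S$. By \eqref{dom}, $|\gamma f-f|_{v_i(\omega)}\to0$ as $N\to\infty$, uniformly in $\gamma$, for each nontrivial $v_i(\omega)$. Now $c=\gamma1$ and $gf=\gamma f/\gamma1$, and each element of $A_0$ is a rational expression in $V_0$. Let $\omega\in\beta I_{\mathcal B}$. For large $N$, every $\gamma\in G^N$ therefore satisfies
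$$|c-1|_{v_i(\omega)}<1,\qquad|ga-a|_{v_i(\omega)}<\varepsilon_{\mathcal B}\quad(a\in A_0)$$
for these indices $i$.

Given finitely many elements of $G^N$, there is a tuple $(w_i)$ in $I_{\mathcal B}$ which satisfies the same strict inequalities, and for which $w_i$ is trivial whenever $v_i(\omega)$ is trivial. By Lemma \ref{bounded}, the given elements act on $K$ isometrically for every $w_i$. The group they generate preserves $\{f\in V:\max_i|f|_{w_i}\leq C\}$, which is finite-dimensional by completeness. For large $C$ this space contains $V_0$, so the action on it is faithful. Thus $G^N$ is an increasing union of linear groups.

\emph{Step 2: the action on residue fields.} Fix $E$, with valuation ring $\mathcal O_E$ and residue field $\kappa_E$. Let $V^j$ be the span of the products of $j$ elements of $V$. Any finite subset of $K$ lies in $f_0^{-1}V^j$ for some $j$ and some nonzero $f_0\in V^j$. Choose these so that the image $V_E$ of $f_0^{-1}V^j\cap\mathcal O_E$ generates $\kappa_E$. There is a smooth affine model $\operatorname{Spec}R$ on which $E$ is cut out by a prime element $\varpi$ and $S[1/f_0]\subset R[1/\varpi]$. Then $V_E\subset R/\varpi R$, so $V_E$ is admissible in $\kappa_E$.

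For $(c,g)\in G^0$, the operator $(c^jg(f_0)/f_0,g)$ preserves $f_0^{-1}V^j$, and its first component is a unit of $\mathcal O_E$. Reduction gives a homomorphism $G^0\to G_{V_E}$. By the induction hypothesis, the image of $G^0$ in $\prod_EG_{V_E}$ is exact. Let $G^*$ be the kernel.

\emph{Step 3: the kernel.} Elements of $G^*$ act trivially on each $\kappa_E$. Taking the residues of $c$ and $g\varpi/\varpi$ defines a homomorphism from $G^*$ to an abelian group, whose kernel lies in $G^1$. Moreover $[G^N,G^N]\subset G^{2N}$, since $\gamma\gamma'-\gamma'\gamma=[\gamma-1,\gamma'-1]$ as operators on $K$. Hence some term of the derived series of $G^*$ lies in the exact group of Step 1. It follows that $G^*$, $G^0$ and $G_\Sigma$ are exact.
\end{proof}

\subsection{Almost equivariant maps}

\begin{prop}\label{almost}
Let $\mathcal B$ be bounded, $F\subset G$ finite and $\varepsilon>0$. There is $\nu:I\to\Prob(\mathcal P)$ with finite total support such that $\|\nu(sx)-s\nu(x)\|<\varepsilon$ for $s\in F$ and $x\in I_{\mathcal B}$.
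\end{prop}

\begin{proof}
For a map $\nu$ on $Z$, put $D_\nu(\omega)=\sum_{s\in F}\|\nu(s\omega)-s\nu(\omega)\|$. The maps $I\to\Prob(\mathcal P)$ with finite total support extend continuously to $\beta I$. They form a convex set, and $D_\nu$ is convex in $\nu$. If the assertion fails, the Hahn--Banach theorem gives a Radon probability measure $\sigma$ on $\beta I_{\mathcal B}$ with $\int D_\nu\,d\sigma\geq\varepsilon$ for all such $\nu$. These maps are dense among Borel maps $Z\to\Prob(\mathcal P)$ in $L^1(\sigma+\sum_{s\in F}s_*\sigma)$. It therefore suffices to construct Borel maps for which $\int D_\nu\,d\sigma$ is arbitrarily small.

The choices in Section 4 are the brackets \eqref{bracket}, a monomial chart, and a rational bound for the parameter. Each ranges over a countable set, subject to countably quantified inequalities in the numbers $|f|_v$. We make the first permissible choice in a fixed enumeration, so that all our maps are Borel. Fix $i$. The set where $v_i$ is trivial is invariant, and there we assign the empty set to $\omega$. We now work on its complement.

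\emph{Reaching an Abhyankar absolute value.} Define maps $\mathsf E_j$ on flagged absolute values as follows. If $d(v)=n$, do nothing. Otherwise replace $v$ by $v_\rho$, where $\rho=\min(1+1/j,\rho_0(v))$ and Proposition \ref{enlarge}(1),(2) hold for $1<\rho\leq\rho_0(v)$. For each flag and each ordering of $\mathcal C(v)$, extend the flag by adjoining the cosets $\log\rho-c$ to $\Lambda(v)$ in that order. Intersect with $\Lambda(v_\rho)\otimes\C$ and delete repetitions. This gives the new finite set of flags. By Proposition \ref{enlarge}(3), for each $s$ and each flagged $v$ we have $\mathsf E_j(sv)=s\mathsf E_j(v)$ for all large $j$.

Start with the map of Lemma \ref{flag}, and apply $\mathsf E_{j_1},\dots,\mathsf E_{j_n}$, choosing the indices large in succession. We obtain a Borel map $\Phi$ such that $\Phi(\omega)$ is always nontrivial, Abhyankar, and dominates $v_i(\omega)$. Outside a set of arbitrarily small $\sigma$-measure, it satisfies $\Phi(s\omega)=s\Phi(\omega)$ for all $s\in F$.

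\emph{Reaching divisors.} Let $(w,\mathcal Q)$ be a nontrivial flagged Abhyankar absolute value. Its chart gives a basis $b_0:\Z^r\to\Lambda(w)$. Let $\pi_j$ be maps expressing the amenability of the action of $GL_r(\Z)$ on complete flags. Then
$$\frac1{|\mathcal Q|}\sum_{Q\in\mathcal Q}b_0\,\pi_j(b_0^{-1}Q)$$
is a finitely supported probability measure on the bases of $\Lambda(w)$. Replacing $b_0$ by another basis changes it by an amount which tends to zero as $j\to\infty$.

Choose a basis $b=(b_1,\dots,b_r)$ according to this measure. For an integer $k\geq1$, consider the $2^r$ homomorphisms $q:\Lambda(w)\to\Q$ with
$$kq(b_h)-\lfloor kb_h\rfloor\in\{0,1\}\qquad(1\leq h\leq r).$$
Their convex hull contains $q_0$. If necessary, increase $k$ until they lie in the neighborhood of Proposition \ref{monomial}. Let $\mathsf R_{j,k}(w)$ be the law of the resulting finite set $\{w_q\}$. By that proposition, $|f|_w\leq\max_q|f|_{w_q}$ on $S$, and
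$$\lim_{j\to\infty}\limsup_{k\to\infty}\|\mathsf R_{j,k}(sw)-s\mathsf R_{j,k}(w)\|=0.$$
By dominated convergence, we can choose $j$ and then $k$ so that the integrated defect of $\mathsf R_{j,k}\circ\Phi$ is arbitrarily small.

Perform this construction independently for $i=1,\dots,m$, and let $\nu(\omega)$ be the law of the union of the $m$ random sets. Every set in its support satisfies \eqref{dom}, so it belongs to $\mathcal P$ by Proposition \ref{stab}. The defects add, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GV}]
Let $F\subset G$ be finite and $\varepsilon>0$. Take $\theta$ and $\mathcal B$ from Proposition \ref{thicken}, and then $\nu$ from Proposition \ref{almost}. Fix a complete flag $\mathcal F_0$ in $\Der$. For $\gamma\in G$, the product measure
$$\Theta(\gamma)=\theta(\gamma E_1,\gamma\mathcal F_0)\times\dots\times\theta(\gamma E_m,\gamma\mathcal F_0)$$
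is supported on complete tuples in $\mathcal B^m$. It satisfies $\|\Theta(s\gamma)-s\Theta(\gamma)\|<m\varepsilon$ for $s\in F$.

Choose an arbitrary marking $x(\mathbf w)$ for every complete tuple $\mathbf w$ of thick absolute values. Put $x(\gamma,\mathbf w)=\gamma\,x(\gamma^{-1}\mathbf w)$. This is a marking of $\mathbf w$, and $x(s\gamma,s\mathbf w)=s\,x(\gamma,\mathbf w)$. The map
$$\gamma\mapsto\sum_{\mathbf w}\Theta(\gamma)(\mathbf w)\,\nu(x(\gamma,\mathbf w))\in\Prob(\mathcal P)$$
has finite total support, and is equivariant under $F$ up to $(m+1)\varepsilon$. By Lemma \ref{criterion}, $G$ is exact.
\end{proof}

\section{Proof of the main theorems}

In this section, we first pass from linear systems to sets of divisors. We then form the twisted coefficient algebra and apply the Bott map. Let $K$ be finitely generated over $\Q$. We may assume that its transcendence degree is positive, since otherwise $\Aut(K)$ is finite.

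\subsection{Groups preserving a set of divisors}
Let $W_0\subset\mathcal D$ be the set of prime divisors of a smooth model of $K$. Let $\mathcal W$ be the set of subsets of $\mathcal D$ which differ from $W_0$ by finitely many elements. Any two models have a common dense open subset. Hence the countable set $\mathcal W$ is independent of the model and is invariant under $\Aut(K)$; see \cite{CC,LU}.

\begin{prop}\label{psaut}
The stabilizer in $\Aut(K)$ of every $W\in\mathcal W$ is exact.
\end{prop}

\begin{proof}
By resolution of singularities, $W$ is the set of prime divisors of an open subset $U$ of a smooth projective model. The class group $\operatorname{Cl}(U)=\Z^{(W)}/\operatorname{div}K^*$ is finitely generated, by the Mordell--Weil and N\'eron--Severi theorems. Its automorphism group is an extension of a linear group by a finite group, so it is exact. It suffices to treat the subgroup $\Gamma_0$ of the stabilizer which acts trivially on $\operatorname{Cl}(U)$.

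Let $H$ be an effective very ample divisor on the projective model, and put $V=H^0(U,\mathcal O(H))\subset K$. This space contains $1$ and generates $K$. It lies in the coordinate ring of any nonempty affine open subset of $U\setminus H$, so it is admissible. For $g\in\Gamma_0$ there is $c\in K^*$ with $gH-H=\operatorname{div}c$ on $U$, and then $(c,g)\in G_V$. Thus $\Gamma_0$ is the quotient of a subgroup of $G_V$ by an abelian normal subgroup. It is exact by Theorem \ref{GV}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aut}]
We may assume that the subgroup $\Gamma$ is finitely generated. A subgroup of finite index embeds in the product of the automorphism groups of the irreducible components, so we may assume that $X$ is integral. Spread out $X$ and the generators of $\Gamma$ to a flat separated scheme $X_R$ of finite type over a finitely generated $\Q$-subalgebra $R$ of the ground field. Then $X_R$ is integral, and $\Gamma$ acts faithfully on it. Let $K$ be its function field. The group $\Gamma\leq\Aut(K)$ preserves the set of prime divisors of the smooth locus of $X_R$ over $\Q$. Proposition \ref{psaut} applies.
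\end{proof}

\subsection{The twisted assembly map}
Let $\Gamma\leq\Aut(K)$. By Proposition \ref{psaut}, Lemma \ref{Y} applies to the action of $\Gamma$ on $\mathcal W$. Let $Y$ and $\eta_j$ be as in that lemma. The group $\Gamma$ acts isometrically on the real affine Hilbert space
$$\mathcal H=\{\xi:\mathcal D\to\R:\xi-1_{W_0}\in\ell^2(\mathcal D)\}.$$

Let $\mathcal A(\mathcal H)$ be the algebra of Higson, Kasparov and Trout \cite{HKT,HK}, regarded as ungraded. We need two of its properties, neither of which requires the action to be proper.
\begin{enumerate}
\item Give $\Omega=[0,\infty)\times\mathcal H$ the weakest topology for which $\xi$ is weakly continuous and $t^2+\|\xi-1_{W_0}\|^2$ is continuous. This is a second countable locally compact $\Gamma$-space, and $C_0(\Omega)$ embeds equivariantly and nondegenerately in the center of $\mathcal A(\mathcal H)$.
\item There is a Bott element $\mathsf b\in KK_1^\Gamma(\C,\mathcal A(\mathcal H))$, whose restriction to every finite subgroup is invertible.
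\end{enumerate}
For (2), recall that each $\xi\in\mathcal H$ gives a nondegenerate homomorphism $C_0(\R)\to\mathcal A(\mathcal H)$. The images of $x(1+x^2)^{-1/2}$ for two points differ by an element of $\mathcal A(\mathcal H)$, and this defines $\mathsf b$. Higson and Kasparov prove that $\mathsf b$ is invertible for proper affine actions \cite[\S8]{HK}; see also \cite{Nis}. Every action of a finite group is proper.

\begin{prop}\label{twisted}
For every separable $\Gamma$-$C^*$-algebra $B$, the assembly map for $\Gamma$ with coefficients in $C(Y)\otimes\mathcal A(\mathcal H)\otimes B$ is an isomorphism.
\end{prop}

\begin{proof}
For $\xi\in\mathcal H$, the set $W(\xi)=\{E:\xi(E)>1/2\}$ belongs to $\mathcal W$. It depends on $\xi$ in an equivariant Borel way. The Borel maps
$$\pi_j:Y\times\Omega\to\Prob(\Gamma),\qquad\pi_j(y,t,\xi)=\eta_j(W(\xi),y),$$
therefore satisfy $\|\pi_j(sx)-s\pi_j(x)\|\to0$ for all $s\in\Gamma$ and $x\in Y\times\Omega$. For actions of countable groups on second countable locally compact spaces, this Borel condition implies topological amenability \cite{Ren}.

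By Tu's theorem \cite{Tu}, the amenable groupoid $(Y\times\Omega)\rtimes\Gamma$ satisfies the Baum--Connes conjecture with coefficients. For an algebra over this groupoid, its assembly map is identified with that of $\Gamma$ \cite{CEO1}. By (1), $C(Y)\otimes\mathcal A(\mathcal H)\otimes B$ is such an algebra.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Both sides of the assembly map commute with increasing unions of groups \cite{BMP}, and with the direct limit over separable invariant subalgebras of $B$ \cite{CE}. So we may assume that $\Gamma$ is finitely generated and $B$ is separable. Let $k$ be the ground field, and write $k(X)=k(x_1,\dots,x_p)$. The generators of $\Gamma$ and their inverses send the $x_i$ to rational expressions with coefficients in a finitely generated subfield $k_0\subset k$. Thus $\Gamma$ acts faithfully on the finitely generated field $K=k_0(x_1,\dots,x_p)$.

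Put $A=C(Y)\otimes\mathcal A(\mathcal H)$. Let $\mathsf b_Y\in KK_1^\Gamma(\C,A)$ be the product of $\mathsf b$ with the unital inclusion $\C\to C(Y)$. Naturality of assembly gives a commutative diagram
$$\begin{CD}
KK^\Gamma_*(\mathcal E\Gamma,B)@>\mu>>K_*(B\rtimes_{\mathrm r}\Gamma)\\
@V{\mathsf b_Y}VV@VV{\mathsf b_Y}V\\
KK^\Gamma_{*+1}(\mathcal E\Gamma,A\otimes B)@>\mu>>K_{*+1}((A\otimes B)\rtimes_{\mathrm r}\Gamma).
\end{CD}$$
A finite subgroup fixes a point of the convex set $Y$, and the linear contraction to that point is equivariant. Together with (2), this shows that $\mathsf b_Y$ is invertible over every finite subgroup. By the going-down principle \cite{CEO2,MN}, an element with this property induces an isomorphism on the source of the assembly map. So the left vertical arrow is an isomorphism. The bottom arrow is an isomorphism by Proposition \ref{twisted}. Therefore the top arrow is injective.
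\end{proof}

\end{document}
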